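\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newtheorem{question}{Question}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\FP}{\mathbb{F}P}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[]{On the Two-Piece Property for Nonorientable Surfaces in Four-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth embedding of the Klein bottle in $\R^4$ which every hyperplane cuts into at most two pieces. Such an embedding is tight, and its existence answers a question going back to Kuiper. The construction exchanges a small disk for an affine copy of a minimal M\"obius band without changing the number of nodal domains of any affine function from two. Iterating it, we embed every closed nonorientable surface tightly in $\R^4$, with any admissible normal Euler number other than the two extreme ones. This completes the list of pairs $(M,n)$ for which a closed surface $M$ has a smooth substantial tight immersion in $\R^n$. The method extends to the complex, quaternionic and octonionic projective planes, and embeds $p\,\CP^2\,\#\,q\,\overline{\CP^2}$ tightly in $\R^7$ for all $p,q\geq1$.
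\end{abstract}
\maketitle

\section{Introduction}

A closed surface in Euclidean space has the \emph{two-piece property} if its intersection with each open half-space is connected or empty. In other words, no affine function has more than one positive or more than one negative nodal domain. For smooth surfaces this is equivalent to \emph{tightness}, the condition that the total absolute curvature be as small as the topology permits \cite{Banchoff2,CecilRyan}.

Kuiper began the classification of smooth tight surfaces around 1960, and two of the three possible codimensions are understood. An immersion is \emph{substantial} if its image lies in no hyperplane. A substantial tight surface in $\R^n$ has $n\leq5$, and for $n=5$ it is a Veronese projective plane \cite{Kuiper62}. In $\R^3$ every closed surface occurs \cite{Kuiper61,KuhnelPinkall} except for the projective plane, the Klein bottle \cite{Kuiper60}, and the projective plane with one handle \cite{Haab}.

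In $\R^4$ there are smooth examples of every positive orientable genus, as well as projections of the Veronese surface \cite{Kuiper62}. Banchoff \cite{Banchoff74} found tight \emph{polyhedral} Klein bottles in $\R^4$ and $\R^5$. The smooth Klein bottle is the basic case left undecided by this work (see \cite{Kuiper80,Kuiper97,BanchoffKuhnel} for accounts of the subject), and we know of no later answer:

\begin{question}
\label{Q}
Does the Klein bottle admit a smooth tight immersion in $\R^4$? More generally, which nonorientable surfaces do?
\end{question}

We answer both parts, and obtain embeddings rather than immersions. Throughout, smooth means $C^\infty$.

\begin{theorem}
\label{Tklein}
The Klein bottle admits a smooth substantial tight embedding in $\R^4$, invariant under a circle of rotations.
\end{theorem}

\begin{theorem}
\label{Tall}
Every closed nonorientable surface admits a smooth substantial tight embedding in $\R^4$.
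\end{theorem}

There is a parallel problem in higher dimensions. Let $\F$ denote the real numbers, complex numbers, quaternions or octonions, and let $k=\dim_\R\F$. The plane $\FP^2$ embeds tightly in $\R^{3k+2}$ and in $\R^{3k+1}$ \cite{Tai,Kuiper80}. Hebda \cite{Hebda} constructed tight connected sums of copies of $\Sph^k\times\Sph^k$, and Thorbergsson \cite{Thorbergsson} found strong topological restrictions on tight $(k-1)$-connected $2k$-manifolds. For $k\geq 2$ the counterpart of the Klein bottle is $\FP^2\#\overline{\FP^2}$, and we know of no earlier tight embedding of it.

\begin{theorem}
\label{Thigh}
For $k\in\{2,4,8\}$ and all $p,q\geq1$, the manifold $p\,\FP^2\,\#\,q\,\overline{\FP^2}$ admits a smooth substantial tight embedding in $\R^{3k+1}$.
\end{theorem}

\subsection*{Brief discussion of the results}

The main result, Theorem \ref{Tblow}, says that a suitable tight $2k$-manifold in $\R^{3k+1}$ can be blown up at any point where it osculates the graph of the Hopf map. The new manifold is tight and again has such points, now of both orientations. Besides Theorems \ref{Tall} and \ref{Thigh}, this gives:
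\begin{itemize}
\item tight embeddings in $\R^4$ of the connected sum of $h\geq2$ projective planes with each normal Euler number allowed by the Whitney--Massey theorem, apart from $\pm2h$;
\item the complete list of closed surfaces with a smooth substantial tight immersion in $\R^n$, for every $n$;
\item a tight embedding in $\R^7$ within the homeomorphism type of each closed simply connected smooth four-manifold whose intersection form is odd and indefinite.
\end{itemize}

\subsection*{Brief discussion of the methods}

For linear functions, the two-piece property holds on embedded minimal surfaces in $\Sph^3$ \cite{Ros} and on embedded free boundary minimal surfaces in the three-ball \cite{LimaMenezes}. Kusner--McGrath \cite{KusnerMcGrath} combined it with two further ideas to characterize the critical catenoid under antipodal symmetry: they split functions on an annulus into even and odd parts under the antipodal involution, and they compare nodal domains by aligning them along the boundary. (The symmetry assumption has since been removed; see \cite{PariseZhu} and the work of Chodosh--Gianocca described there.)

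Our construction also involves the two-piece property and the antipodal involution of an annulus, but it produces surfaces instead of ruling them out. None of the theorems of \cite{KusnerMcGrath} is needed. On a minimal surface every nodal domain of an affine function reaches the boundary, so a minimal piece can be exchanged for another one, aligned with it along the boundary, without creating nodal domains. Proposition \ref{Preplace} is the form of this principle that we use. The projected Veronese surface contains a piece modeled on the minimal disk $y=x^2$ in $\C^2$, whose coordinates restrict to multiples of $e^{i\theta}$ and $e^{2i\theta}$ on circles. Splitting by parity extends these same boundary functions harmonically to an annulus modulo its antipodal involution, that is, to a M\"obius band. The disk and the band differ in Euler characteristic by one, so the exchange adds a cross-cap.

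The band is an affine image of de Oliveira's minimal M\"obius strip \cite{Oliveira}, part of which is the critical M\"obius band of Fraser--Schoen \cite{FraserSchoen}. Modifying a tight manifold while controlling the indices of its height functions is an old technique, used for attaching handles in \cite{Kuiper61,Hebda}. What is new here is the blow-up which meets this requirement.

\section{Height Functions and the Two-Piece Property}
\label{Sheight}

Let $M\subset\R^N$ be a closed, connected, smooth embedded submanifold of even dimension $2k$. For $v\in\R^N$, write $h_v=\langle v,\cdot\rangle|_M$ for the \emph{height function} in direction $v$. By Sard's theorem, $h_v$ is a Morse function for almost every $v$. We call $M$ \emph{tight} if almost every $h_v$ has exactly $\sum_i\dim H_i(M;\Z_2)$ critical points. This is the least number the Morse inequalities allow, so the condition says that the Chern--Lashof total absolute curvature \cite{ChernLashof} attains its homological lower bound.

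\subsection*{Lacunary submanifolds}

All our examples have the following property, which is invariant under affine isomorphisms of $\R^N$.

\begin{definition}
We call $M$ \emph{lacunary} if almost every height function is a Morse function with exactly one critical point of index $0$, exactly one of index $2k$, and all others of index $k$.
\end{definition}

\begin{lemma}
\label{Ltight}
A lacunary submanifold is tight and has the two-piece property.
\end{lemma}
\begin{proof}
Consider the mod $2$ Morse complex of a height function as in the definition. If $k\geq2$, no two indices which occur are consecutive, so the differential vanishes. If $k=1$, it vanishes because $H_0(M;\Z_2)$ and $H_2(M;\Z_2)$ are nonzero while the chain groups in these degrees are one-dimensional. Hence $M$ is tight.

Each component of $\{h_v>c\}$ contains a local maximum of $h_v$, so this set is connected or empty for almost every $v$ and every $c$. For arbitrary $v$, any two points of $\{h_v>c\}$ lie in a subset $\{h_{v'}>c'\}\subset\{h_v>c\}$ with $v'$ generic and close to $v$. They therefore lie in one component.
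\end{proof}

\subsection*{Saddle points and replacement}

Recall that $p\in M$ is a critical point of $h_v$ exactly when $v\perp T_pM$.

\begin{definition}
A point $p\in M$ is a \emph{saddle point} if for every $v\perp T_pM$ the Hessian of $h_v$ at $p$ has at most $k$ positive eigenvalues.
\end{definition}

Replacing $v$ by $-v$ shows that these Hessians also have at most $k$ negative eigenvalues. Thus a nondegenerate critical point located at a saddle point has index $k$. We will use three immediate properties of this notion:
\begin{enumerate}[label=(S\arabic*)]
\item it is invariant under affine isomorphisms;
\item the saddle points form a closed subset of $M$, since having $k+1$ positive eigenvalues is an open condition on the normal bundle;
\item a point $(x,f(x))$ on the graph of $f:\R^{2k}\to\R^{N-2k}$ is a saddle point if and only if the Hessian of $\langle f,n\rangle$ at $x$ has at most $k$ positive eigenvalues for every unit vector $n$.
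\end{enumerate}
When $k=1$, every point of a minimal surface is a saddle point.

\begin{prop}
\label{Preplace}
Let $M,M'\subset\R^N$ be closed connected submanifolds of dimension $2k$, and let $Z\subset M'$ be compact. Suppose that:
\begin{enumerate}[label=\emph{(\alph*)}]
\item $M$ is lacunary;
\item $M'\setminus Z$ is an open subset of $M$;
\item every point of $Z$ is a saddle point of $M'$.
\end{enumerate}
Then $M'$ is lacunary.
\end{prop}
\begin{proof}
For almost every $v$, the height function on $M$ is as in the definition and the one on $M'$ is Morse. By (c), the critical points on $M'$ which lie in $Z$ have index $k$. By (b), the others are critical points on $M$, with the same indices. So only the indices $0$, $k$ and $2k$ occur on $M'$, the first and last at most once each. Both do occur, because $M'$ is compact.
\end{proof}

\section{Minimal M\"obius Bands and Hopf Maps}
\label{Smodel}

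\subsection*{The antipodal quotient of an annulus}

The antipodal involution of the annulus $\R\times\Sph^1$ is $\alpha(t,\theta)=(-t,\theta+\pi)$. Under $\theta\mapsto\theta+\pi$ the function $e^{i\theta}$ is odd and $e^{2i\theta}$ is even, so $\sinh t\,e^{i\theta}$ and $\cosh2t\,e^{2i\theta}$ are $\alpha$-invariant harmonic functions. For $\eps>0$ they define an embedded M\"obius band
\begin{equation}
\label{Eband}
(x,y)=\big(\sqrt{2\eps}\,\sinh t\,e^{i\theta},\ \eps\cosh2t\,e^{2i\theta}\big)\in\C^2 .
\end{equation}
It is an affine image of the minimal band $(2\sinh t\,e^{i\theta},\cosh2t\,e^{2i\theta})$ of \cite{Oliveira,FraserSchoen}. Over $x\neq0$ it is the graph of
\[
y=x^2+\eps\,\frac{x^2}{|x|^2},
\]
so away from the origin it converges to the disk $y=x^2$ as $\eps\to0$. This last description makes sense over each $\F$.

\subsection*{Hopf maps}

The Hopf map $\eta:\F^2\to\R\oplus\F=\R^{k+1}$ is
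\[
\eta(x)=\big(|x_1|^2-|x_2|^2,\ 2x_2\bar x_1\big).
\]
It satisfies $|\eta(x)|=|x|^2$. For $k=1$ it is the map $x\mapsto x^2$ on $\R^2=\C$.

For a unit vector $n=(n_0,n')$, the quadratic form
\[
\eta_n(x):=\langle\eta(x),n\rangle=n_0\big(|x_1|^2-|x_2|^2\big)+2\langle x_2,n'x_1\rangle
\]
has a traceless matrix whose square is the identity. Its eigenvalues are therefore $\pm1$, each with multiplicity $k$. The $(+1)$-eigenspace is
\[
\ell_n=\{x\in\F^2:\eta(x)=|x|^2n\},
\]
and the $(-1)$-eigenspace is $\ell_{-n}$. These spaces form a smooth vector bundle
\[
E=\{(x,n)\in\F^2\times\Sph^k:x\in\ell_n\}
\]
over $\Sph^k$. The projection $(x,n)\mapsto x$ maps the complement of the zero section diffeomorphically onto $\F^2\setminus\{0\}$. For $\eps>0$ we define
\begin{equation}
\label{EB}
B_\eps:=\big\{\big(x,(|x|^2+\eps)n\big):(x,n)\in E\big\}\subset\F^2\times\R^{k+1}.
\end{equation}
This is a smooth embedded copy of $E$. It consists of the graph of $\eta+\eps\eta/|x|^2$ over $x\neq0$, together with the \emph{exceptional sphere} $\{0\}\times\eps\Sph^k$. For $k=1$ it is the band \eqref{Eband}.

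\begin{lemma}
\label{Lsaddle}
Let $g$ be a smooth function near $r>0$ such that
\begin{equation}
\label{Eg}
g''(r)\geq0\quad\text{and}\quad0\leq rg'(r)\leq4g(r).
\end{equation}
Then the graph of $g(|x|)\,\eta(x)/|x|^2$ consists of saddle points over $|x|=r$.
\end{lemma}
\begin{proof}
Fix a unit vector $n$ and write $x=x_++x_-$ with $x_\pm\in\ell_{\pm n}$. Set $|x_+|=r\cos\theta$ and $|x_-|=r\sin\theta$. By (S3), we must show that the Hessian of
\[
u:=g(|x|)\,\frac{\eta_n(x)}{|x|^2}=g(r)\cos2\theta
\]
has at most $k$ positive eigenvalues. By continuity we may assume that $x_+$ and $x_-$ are nonzero. Since $u$ depends only on $|x_+|$ and $|x_-|$, its Hessian is block diagonal with respect to the three subspaces
\[
\operatorname{span}(x_+,x_-),\qquad\ell_n\cap x_+^\perp,\qquad\ell_{-n}\cap x_-^\perp .
\]
On the first, in the polar orthonormal frame, it equals
\[
\begin{pmatrix}
g''\cos2\theta&-2(g/r)'\sin2\theta\\[2pt]
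-2(g/r)'\sin2\theta&r^{-2}(rg'-4g)\cos2\theta
\end{pmatrix}.
\]
The determinant is nonpositive by \eqref{Eg}, so this block has at most one positive eigenvalue. The second subspace has dimension $k-1$, so it contributes at most $k-1$. On the third, the Hessian is the identity multiplied by
\[
\frac1{|x_-|}\frac{\partial u}{\partial|x_-|}=\frac{-2g+(rg'-2g)\cos2\theta}{r^2},
\]
which is nonpositive because $|rg'-2g|\leq2g$.
\end{proof}

\begin{corollary}
\label{Csaddle}
Every point of $B_\eps$ is a saddle point.
\end{corollary}
\begin{proof}
Off the exceptional sphere, apply Lemma \ref{Lsaddle} with $g=r^2+\eps$. On the exceptional sphere, use (S2).
\end{proof}

\subsection*{Projective planes}

The standard embedding of $\FP^2$ consists of the rank one Hermitian projections of size three. Up to an affine isomorphism it is the closure in $\R^{3k+2}$ of the image of
\begin{equation}
\label{Estd}
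\F^2\ni x\mapsto\frac{(x,\ \eta(x),\ 1)}{1+|x|^2}.
\end{equation}
We use the classical fact that each of its Morse height functions has exactly three critical points, of indices $0$, $k$ and $2k$ \cite{Tai,Kuiper80}. For $k=1$ this is the statement that a quadratic form on $\R^3$ with distinct eigenvalues has three critical points on $\RP^2$. When $k\geq2$ we orient $\FP^2$ by the chart \eqref{Estd}.

In terms of $x'=x/|x|^2$ and $n=\eta(x)/|x|^2$, the point \eqref{Estd} equals $(x',n,|x'|^2)/(1+|x'|^2)$. Hence inversion extends to a diffeomorphism
\begin{equation}
\label{Einv}
\FP^2\setminus\{|x|<1\}\longrightarrow E\cap\{|x'|\leq1\}.
\end{equation}
It is the identity on the boundary sphere, and it reverses the orientation of $\F^2$.

Let $V\subset\F^2\times\R^{k+1}$ be the image of the standard embedding when its last coordinate is dropped. The next lemma is also classical.

\begin{lemma}
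\label{LV}
The set $V$ is a lacunary embedded copy of $\FP^2$. Near the origin it is the graph of a map of the form $\eta(x)+O(|x|^4)$.
\end{lemma}
\begin{proof}
Let $(X,Y)$ denote the retained coordinates. The dropped one equals $1-|Y|$, so the projection is injective and has a smooth inverse where $Y\neq0$. The only point with $Y=0$ is $x=0$. Near it, $X=x/(1+|x|^2)$ is a coordinate system and $Y=(1+|x|^2)\eta(X)$. Finally, each height function of $V$ is a height function of the standard embedding.
\end{proof}

\section{On Klein Bottles Embedded in Four-Space}
\label{Sklein}

A single cross-cap can be added explicitly, keeping the rotational symmetry of $V$. In this section $k=1$ and $\R^4=\C^2$. Given a plane curve $\gamma$ which is symmetric under $(r,g)\mapsto(-r,g)$, let
\[
S(\gamma):=\{(re^{i\theta},ge^{2i\theta}):(r,g)\in\gamma,\ \theta\in\R\}.
\]
By \eqref{Estd}, $V=S(\gamma_0)$, where $\gamma_0$ is the circle $r^2+g^2=g$. This circle touches the axis $g=0$ at the origin, and we will lift it off that axis.

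\begin{proof}[Proof of Theorem \ref{Tklein}]
The lower arc of $\gamma_0$ is the graph of the convex function $g_0(r)=\frac12-\sqrt{\frac14-r^2}$. For $0\leq r\leq\frac14$ we have $g_0\leq\frac13$, and so
\[
0\leq rg_0'=\frac{g_0(1-g_0)}{\frac12-g_0}\leq4g_0 .
\]
Choose a smooth nondecreasing function $\chi:[0,\frac14]\to[0,1]$ which vanishes near $0$ and equals $1$ near $\frac14$. Define
\[
g(r):=g_0\big(\tfrac14\big)-\int_{|r|}^{1/4}\chi(s)\,g_0'(s)\,ds,\qquad|r|\leq\tfrac14 .
\]
Then $g$ is smooth, even and positive, it agrees with $g_0$ near $r=\pm\frac14$, and $g_0\leq g\leq g_0(\frac14)$. For $0<r\leq\frac14$,
\[
g''=\chi'g_0'+\chi g_0''\geq0\quad\text{and}\quad0\leq rg'\leq rg_0'\leq4g_0\leq4g,
\]
so \eqref{Eg} holds.

Let $\gamma$ be obtained from $\gamma_0$ by substituting the graph of $g$ for that of $g_0$ over $|r|\leq\frac14$. It is a smooth simple closed curve in the open upper half-plane. On that half-plane, the map $(r,g,\theta)\mapsto(re^{i\theta},ge^{2i\theta})$ is an immersion which identifies only the points $(r,g,\theta)$ and $(-r,g,\theta+\pi)$. This involution of the torus $\gamma\times\Sph^1$ is free and reverses orientation. Hence $K:=S(\gamma)$ is a smooth embedded Klein bottle, invariant under $(x,y)\mapsto(e^{i\theta}x,e^{2i\theta}y)$. It is substantial because it contains the curve $\frac12(e^{i\theta},e^{2i\theta})$.

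Let $Z\subset K$ be the M\"obius band swept out by the graph of $g$. By Lemma \ref{Lsaddle} and (S2), all of its points are saddle points. Since $K\setminus Z$ is open in $V$, Lemma \ref{LV} and Proposition \ref{Preplace} show that $K$ is lacunary. It is tight by Lemma \ref{Ltight}.
\end{proof}

\section{Main Results}
\label{Smain}

To repeat the construction we give up the symmetry and work locally. In this section $M^{2k}\subset\R^{3k+1}$ is closed, connected and embedded, and it is oriented if $k\geq2$.

\subsection*{Hopf charts}

\begin{definition}
A \emph{Hopf chart} for $M$ is a system of affine coordinates $(x,y)\in\F^2\times\R^{k+1}$ on $\R^{3k+1}$ in which $M$ is, near the origin, the graph of a smooth map $\eta(x)+O(|x|^3)$.

Its \emph{sign} $s\in\{\pm1\}$ is defined as follows. For $k\geq2$, $s=1$ if $x$ is a positively oriented chart on $M$. For $k=1$, $s=1$ if $(x,y)$ is a positively oriented chart on $\R^4$.
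\end{definition}

By Lemma \ref{LV}, $V$ has a Hopf chart of sign $1$. A submanifold with a Hopf chart is substantial, since the components of $x$ and $\eta(x)$ are linearly independent polynomials of degree one and two.

\begin{lemma}
\label{Lcharts}
Fix affine coordinates $(x,y)$, and measure signs so that these coordinates have sign $1$. For $k\geq 2$ this means that the graph of $\eta$ and the manifold $B_\eps$ are oriented by $x$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The graph of $\eta$ has a Hopf chart of sign $1$ at each of its points.
\item The manifold $B_\eps$ has a Hopf chart of sign $-1$ at the point $x=0$, $y=(\eps,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\eta$ is quadratic, the coordinates $x-a$ and $y-\eta(a)-d\eta_a(x-a)$ form a Hopf chart at $(a,\eta(a))$. They have sign $1$, which proves (i).

For (ii), parametrize $E$ near the given point by $(w,u)\in\F^2$, setting
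\[
x=(w,uw),\qquad n=\frac{(1-|u|^2,\ 2u)}{1+|u|^2}.
\]
Here $x\in\ell_n$ because $(uw)\bar w=|w|^2u$, which holds also for octonions. Write $y=(y_0,y')$, and let $O_j$ denote terms of order at least $j$ in $(w,u)$. On $B_\eps$, \eqref{EB} gives
\[
y_0=\eps+|w|^2-2\eps|u|^2+O_4,\qquad y'=2\eps u+O_3 .
\]
Introduce the affine coordinates
\begin{equation}
\label{Enew}
\xi=\big(\bar x_1,\ y'/\sqrt{2\eps}\big),\qquad\zeta=\big(y_0-\eps,\ 2\sqrt{2\eps}\,x_2\big).
\end{equation}
On $B_\eps$ we have $\xi=(\bar w,\sqrt{2\eps}\,u)+O_3$, and therefore $\zeta=\eta(\xi)+O(|\xi|^4)$. So $(\xi,\zeta)$ is a Hopf chart.

If $k=1$, then up to positive factors and a translation, \eqref{Enew} transposes $x_2$ and $y'$, so its sign is $-1$. If $k\geq2$, the Jacobian of $(w,u)\mapsto x$ is the determinant of right multiplication by $w$. This is positive for $w\neq0$, as $\F\setminus\{0\}$ is connected. Thus $(w,u)$ is positively oriented. Conjugation on $\F$ has determinant $(-1)^{k-1}=-1$, so $\xi$ is negatively oriented.
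\end{proof}

\subsection*{Normal Euler numbers}

A closed surface $M\subset\R^4$, orientable or not, has a \emph{normal Euler number} $e(M)\in\Z$. It is the sum of the indices of the zeros of any continuous section of the normal bundle $\R^4/TM$ with isolated zeros. Each index is computed with local orientations of the tangent and normal bundles which together give the orientation of $\R^4$.

Where $M$ is a graph $y=f(x)$, the normal bundle is identified with the $y$-plane by $(a,b)\mapsto b-df(a)$. The index of a zero is then its winding number, multiplied by the sign of the coordinates $(x,y)$.

\begin{lemma}
\label{LeV}
For $k=1$ we have $e(V)=2$.
\end{lemma}
\begin{proof}
On $V$ we have $|x|^2+(|y|-\frac12)^2=\frac14$. The field $\big(|y|x,(|y|-\frac12)y\big)$ is $|y|/2$ times the gradient of the left side, so it is normal to $V$. It vanishes only at the origin. There it corresponds to $-\frac12x^2+O(|x|^4)$, which has winding number $2$.
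\end{proof}

\subsection*{Blowing up}

\begin{theorem}
\label{Tblow}
Suppose $M^{2k}\subset\R^{3k+1}$ is lacunary and has a Hopf chart of sign $s$. Then there is a lacunary $M'\subset\R^{3k+1}$ with Hopf charts of both signs, such that the following hold:
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $k\geq2$, then as an oriented manifold $M'\cong M\#\overline{\FP^2}$ when $s=1$, and $M'\cong M\#\FP^2$ when $s=-1$.
\item If $k=1$, then $M'\cong M\#\RP^2$ and $e(M')=e(M)-2s$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first normalize the chart. For $\delta>0$, the coordinates $(x/\delta,y/\delta^2)$ form another Hopf chart of sign $s$. Passing to them replaces the graphing map $f$ by $\delta^{-2}f(\delta\,\cdot)$, which converges smoothly to $\eta$ on compact sets as $\delta\to0$. Let
\[
\Bcal:=\{|x|\leq5,\ |y|\leq26\}.
\]
Since $M$ is compact and embedded, we may therefore assume that $M\cap\Bcal$ is the graph over $|x|\leq5$ of a map $f$ as close to $\eta$ in $C^2$ as we wish.

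Fix smooth functions $\chi_1,\chi_2:\F^2\to[0,1]$ with $\chi_1=1$ on $|x|\leq1$, $\chi_1=0$ on $|x|\geq2$, $\chi_2=0$ on $|x|\leq3$, and $\chi_2=1$ on $|x|\geq4$. For small $\eps>0$, set
\[
\tilde f:=\eta+\eps\chi_1\frac{\eta}{|x|^2}+\chi_2(f-\eta),\qquad0<|x|\leq5 .
\]
Let $M'$ be the union of $M\setminus\Bcal$, the graph of $\tilde f$, and the sphere $\{0\}\times\eps\Sph^k$. Inside $\Bcal$, it coincides with $B_\eps$ over $|x|\leq1$, with the graph of $\eta$ over $2\leq|x|\leq3$, and with $M$ over $4\leq|x|\leq5$. Also $|\tilde f|<26$. Hence $M'$ is a closed connected embedded submanifold. For $k\geq2$ we give it the orientation which agrees with that of $M$ outside $\Bcal$.

We next check that $M'$ is lacunary. Let $Z$ be the part of $M'\cap\Bcal$ over $|x|\leq4$, so that $M'\setminus Z$ is open in $M$. Over $|x|\leq1$, the points of $Z$ are saddle points by Corollary \ref{Csaddle}. For every unit vector $n$, the Hessian of $\eta_n$ has the eigenvalues $2$ and $-2$, each with multiplicity $k$. On $1\leq|x|\leq4$ the map $\tilde f$ is $C^2$-close to $\eta$, provided $\eps$ and $\|f-\eta\|_{C^2}$ are small. The Hessian of $\langle\tilde f,n\rangle$ then has signature $(k,k)$ there for all $n$. By (S3), the rest of $Z$ consists of saddle points as well, and Proposition \ref{Preplace} applies.

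By Lemma \ref{Lcharts}, $M'$ has Hopf charts of sign $s$ over $2<|x|<3$, and one of sign $-s$ on the exceptional sphere.

As a smooth manifold, $M'$ is obtained from $M$ by removing the coordinate ball $|x|<1$ and attaching $E\cap\{|x|\leq1\}$ along its boundary by $(x,n)\mapsto x$. By \eqref{Einv}, the attached piece is $\FP^2$ with a coordinate ball removed, so $M'$ is a connected sum of $M$ and $\FP^2$. If $k\geq2$, the piece carries $s$ times the orientation given by $x$. Since \eqref{Einv} reverses orientation, this is $-s$ times the orientation of $\FP^2$. This proves (i) and the first assertion of (ii).

It remains to compute $e(M')$ when $k=1$. The constant vector $a=\partial/\partial y'$ is never tangent to a graph over the $x$-plane. It therefore defines a normal section on $M\cap\Bcal$ without zeros, and one on $M'\cap\Bcal$ whose zeros lie on the exceptional circle. Extending both sections in the same way outside $\Bcal$, we see that $e(M')-e(M)$ is the sum of the indices of these zeros.

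The tangent plane of $B_\eps$ at $(0,\eps n)$ is $\ell_n\times n^\perp$, which contains $a$ exactly when $n=\pm(1,0)$. At $n=(1,0)$ we use the chart \eqref{Enew}, in which $a$ is a positive multiple of $\partial/\partial\xi_2$. Up to this multiple, the section is
\[
-\frac{\partial\eta}{\partial\xi_2}+O(|\xi|^2)=(2\xi_2,-2\xi_1)+O(|\xi|^2).
\]
Its winding number is $1$ and the chart has sign $-s$, so the index is $-s$. In complex notation, the map $(x,y)\mapsto(ix,-y)$ preserves $B_\eps$ and the orientation of $\R^4$, exchanges the two zeros, and sends $a$ to $-a$. A section of a plane bundle and its negative have the same indices, so the second zero has index $-s$ too. Hence $e(M')=e(M)-2s$.
\end{proof}

\section{Applications}
\label{Sapplications}

We now apply Theorem \ref{Tblow} repeatedly, starting from $V$. The first blow-up uses a chart of sign $1$, and at each later step either sign is available. Every manifold obtained in this way is tight by Lemma \ref{Ltight}, and is substantial because it has a Hopf chart.

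\subsection*{Nonorientable surfaces}

Write $N_h$ for the connected sum of $h$ projective planes. By the Whitney--Massey theorem \cite{Massey}, the normal Euler numbers of smooth embeddings of $N_h$ in $\R^4$ are exactly $-2h,-2h+4,\dots,2h$. Together with Lemma \ref{LV}, which covers $h=1$, the following result proves Theorem \ref{Tall}.

\begin{corollary}
\label{Ceuler}
Let $h\geq2$, and let $e$ be an integer with $e\equiv2h\pmod4$ and $|e|\leq2h-4$. Then $N_h$ has a smooth substantial tight embedding in $\R^4$ with normal Euler number $e$.
\end{corollary}
\begin{proof}
By Lemma \ref{LeV} and Theorem \ref{Tblow}(ii), the first blow-up of $V$ is a Klein bottle with normal Euler number $0$. Perform $h-2$ further blow-ups, $j$ of them in charts of sign $-1$. The result is a copy of $N_h$ with normal Euler number $4j-2(h-2)$. As $j$ runs from $0$ to $h-2$, this takes all the stated values.
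\end{proof}

\subsection*{Tight surfaces in all codimensions}

\begin{corollary}
A closed connected surface $M$ admits a smooth substantial tight immersion in $\R^n$ if and only if one of the following holds:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $n=3$ and $M$ is not $N_1$, $N_2$ or $N_3$;
\item $n=4$ and $M$ is not the sphere;
\item $n=5$ and $M=N_1$.
\end{enumerate}
In cases \emph{(ii)} and \emph{(iii)} the immersion can be taken to be an embedding.
\end{corollary}
\begin{proof}
For $n\neq4$ this restates the results of \cite{Kuiper60,Kuiper61,Kuiper62,KuhnelPinkall,Haab} recalled in the introduction. Let $n=4$. A tight sphere is a convex surface in a three-dimensional affine subspace \cite{ChernLashof}, so it is not substantial. Each orientable surface of positive genus has a smooth substantial tight embedding in $\R^4$ by Kuiper's examples \cite{Kuiper62,CecilRyan}. The remaining surfaces are covered by Theorem \ref{Tall}.
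\end{proof}

\subsection*{Connected sums of projective planes}

\begin{proof}[Proof of Theorem \ref{Thigh}]
By Theorem \ref{Tblow}(i), the first blow-up of $V$ is $\FP^2\#\overline{\FP^2}$. Follow it by $p-1$ blow-ups in charts of sign $-1$ and $q-1$ blow-ups in charts of sign $1$.
\end{proof}

In particular, the blow-up of $\CP^2$ at any finite number of points embeds tightly in $\R^7$.

\begin{corollary}
Every closed simply connected smooth four-manifold with odd indefinite intersection form is homeomorphic to a smooth substantial tight submanifold of $\R^7$.
\end{corollary}
\begin{proof}
An odd indefinite unimodular form is isomorphic to $p\langle1\rangle\oplus q\langle-1\rangle$ for some $p,q\geq1$. By Freedman's theorem \cite{Freedman}, closed simply connected smooth four-manifolds with isomorphic intersection forms are homeomorphic. Now apply Theorem \ref{Thigh} with $k=2$.
\end{proof}

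\subsection*{Limits of the construction}

\begin{remark}[Definite sums]
Since the first blow-up is made in a chart of sign $1$, our construction does not produce $N_h$ with $h\geq2$ and $|e|=2h$. For the same reason it does not produce $\FP^2\#\FP^2$ when $k\geq2$. We do not know whether these admit smooth tight embeddings in $\R^{3k+1}$.
\end{remark}

\begin{remark}[Analytic surfaces]
Our examples agree with $V$ on an open set, so they are not real analytic. Whether the Klein bottle has an analytic tight embedding in $\R^4$ is not decided here.
\end{remark}

\end{document}
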